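\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\TT{{\mathcal T}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\slim}{\mathop{\sigma\text{-}\mathrm{lim}}}
\newcommand{\tlim}{\mathop{\tau\text{-}\mathrm{lim}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Uniqueness and stability of the predual of a Lipschitz space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every pointed metric space $M$ the Lipschitz-free space $\F(M)$ is the only isometric predual of $\Lip_0(M)$, and that this uniqueness is stable: a predual with distortion $1+\eps$ lies within $C\eps^{1/3}$ of $\F(M)$ in the gap metric, where $C$ is absolute. The proof rests on a gliding hump principle for comparing two weak$^*$ topologies and on a minimax argument over almost geodesic chains. As applications, isometries of Lipschitz spaces are automatically weak$^*$ continuous, and isomorphisms of small distortion are close to adjoint operators whenever $\F(M)$ is complemented in its bidual.
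\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a pointed metric space, and let $\Lip_0(M)$ be the space of real or complex Lipschitz functions vanishing at the base point, normed by the Lipschitz constant. It is the dual of the Lipschitz-free space $\F(M)$, the closed span of the point evaluations. The unique predual problem asks whether it has any other isometric predual. We answer this question in a quantitative form.

Call a closed subspace $Y\subset\Lip_0(M)^*$ an \emph{$\eps$-predual} if the restriction map $\Lip_0(M)\to Y^*$ is onto and
\[
\|f\|\le(1+\eps)\sup_{y\in B_Y}|y(f)|,\qquad f\in\Lip_0(M).
\]
If $T:\Lip_0(M)\to Z^*$ is an isomorphism with $\|T\|\,\|T^{-1}\|\le1+\eps$, then $T^*Z$ is an $\eps$-predual. The $0$-preduals are the isometric preduals.

\begin{mainthm}
There is an absolute constant $C$ such that, for every pointed metric space $M$, every $0\le\eps\le1$ and every $\eps$-predual $Y$ of $\Lip_0(M)$,
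\[
\sup_{y\in B_Y}\dist(y,\F(M))\le C\eps^{1/3},\qquad
\sup_{\mu\in B_{\F(M)}}\dist(\mu,Y)\le C\eps^{1/3}.
\]
In particular, $\F(M)$ is the only isometric predual of $\Lip_0(M)$.
\end{mainthm}

For an interval, uniqueness is Grothendieck's theorem on $L^1$ \cite{Grot}. General sufficient conditions are the Radon--Nikod\'ym property, property (X) of Godefroy and Talagrand \cite{GT}, and being separable and L-embedded \cite{Pfit}; see the survey \cite{Gode}. Each of them excludes copies of $c_0$, while $\F(c_0)$ contains one \cite{GK}. Weaver \cite{Weav} treated bounded metric spaces and convex sets, and left the general case open. A recent note of Aliaga, C\'uth and Vico \cite{ACV}, which we quote from memory and do not use, reports a gap in a lemma of \cite{Weav} and gives a valid proof for convex subsets of Banach spaces.

Theorem \ref{thm:main} makes no assumption on $M$. Its case $\eps>0$, a statement in the spirit of the Amir--Cambern theorem \cite{Amir,Camb}, is to our knowledge new even for compact spaces and for convex sets. It leads to an isomorphism $Y\simeq\F(M)$ when $\F(M)$ is complemented in its bidual and $\eps$ is small (Corollary \ref{cor:iso}). We do not know whether complementation is needed for this, or whether the exponent $1/3$ can be improved.

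The starting point is the method of Perfekt \cite{Perf}. In a space defined by a little-$o$ condition, he extracts a $c_0$-subsequence from any normalized sequence that tends to zero in a weaker norm. He deduces that weakly compact operators are dominated by the weaker norm, up to a small multiple of the original one. We seek the same kind of domination for the elements of $Y$, with pointwise convergence in place of the weaker norm. The extraction fails in $\Lip_0(M)$ as it stands: the primitives of the Rademacher functions tend uniformly to zero and span $\ell^1$. We therefore cut a pointwise null family into pieces for which a gliding hump does work, and a remainder which is almost flat along every almost geodesic chain between two given points. Theorem \ref{thm:hump} shows that the two weak$^*$ topologies nearly agree on the pieces, and the remainder is estimated directly.

Several ingredients have antecedents. Theorem \ref{thm:hump} is a quantitative form of the observation of Godefroy and Talagrand that the weak$^*$ sum of a weakly unconditionally Cauchy series does not depend on the isometric predual. Restriction to segments is used in \cite{Weav}. The passage to compact sets is related to \cite{Kalt,ANPP}, and the use of discounted metrics and curve fragments to \cite{AGPP}.

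Section \ref{sec:prelim} fixes notation and records a basic test. Section \ref{sec:results} contains the proofs, and Section \ref{sec:examples} the applications.

\section{Definitions and preliminaries}\label{sec:prelim}

We may assume that $M$ is complete. Put $X=\Lip_0(M)$, and regard every Lipschitz function as an element of $X$ by subtracting a constant. We write $\|f\|$ for the Lipschitz constant, $\|f\|_\infty$ for the supremum norm, and $B(z,r)$ for closed balls. For $S\subset M$ let $S_r=\{z:d(z,S)\le r\}$. Let $\chi_{S,r}$ be the function of $d(\cdot,S)$ which is $1$ on $S_r$, vanishes off $S_{2r}$, and is affine in between. The letter $C$ denotes absolute constants.

Fix $0<\eps\le1$ and an $\eps$-predual $Y$. This covers the isometric case, since a $0$-predual is an $\eps$-predual for every $\eps$. Put $\sigma=\sigma(X,\F(M))$ and $\tau=\sigma(X,Y)$. Bounded pointwise convergence implies $\sigma$-convergence, and the norm is $\sigma$-lower semicontinuous.

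A \emph{family} $f=(f_i)$ is an indexed collection of real Lipschitz functions, together with an ultrafilter on the index set, such that $\|f\|:=\lim_i\|f_i\|<\infty$. All limits are taken along ultrafilters, and ``for most $i$'' refers to the ultrafilter. An iterated limit is a limit along the product ultrafilter. Algebraic and lattice operations on families are performed termwise. Since $X$ is isomorphic to $Y^*$, the limit
\[
[f]=\tlim_i f_i\in X
\]
exists. It is linear in $f$ and satisfies
\begin{equation}\label{eq:lsc}
\|g+[f]\|\le(1+\eps)\lim_i\|g+f_i\|,\qquad g\in X.
\end{equation}
If $\|f\|\le1$, we may divide $f_i$ by $\max(1,\|f_i\|)$ without changing $[f]$, and so assume that every $f_i$ is $1$-Lipschitz.

A family is \emph{null} if $f_i\to0$ pointwise, and \emph{uniformly null} if $\|f_i\|_\infty\to0$. It is \emph{$r$-escaping} if, for each $z\in M$, most $f_i$ vanish on $B(z,r)$. Note that if $f\ge0$ is null and $\|f\|\le1$, then $(f-2r)_+$ is $r$-escaping. Our aim is to show that $[f]$ is small for every null family $f$.

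\begin{lemma}\label{lem:test}
Let $f$ be a family, $g$ a real Lipschitz function, and $c>0$. Suppose that for each $\delta>0$ and most $i$,
\[
|g(z)-g(z')|+c|f_i(z)-f_i(z')|\le(1+\delta)d(z,z'),\qquad z,z'\in M.
\]
Then, for all $u,v\in M$,
\[
c\,|[f](u)-[f](v)|\le(1+\eps)d(u,v)-|g(u)-g(v)|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lsc}, $\|\lambda g+c[f]\|\le1+\eps$ for every unimodular scalar $\lambda$. Choose $\lambda$ so that the increments of $\lambda g$ and $[f]$ between $u$ and $v$ have the same argument.
\end{proof}

\begin{lemma}\label{lem:local}
If $\|f\|\le1$ and most $f_i$ vanish on $B(u,2d(u,v))$, then $|[f](u)-[f](v)|\le2\eps\,d(u,v)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:test} with $c=1/2$ and $g=(d(u,v)-d(u,\cdot))_+$. The increments of $g$ and $f_i$ can both be nonzero only if, say, $g(z)>0$ and $d(u,z')>2d(u,v)$. In that case $|g(z)-g(z')|\le d(z,z')/2$.
\end{proof}

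We also use the following elementary fact. If $K$-Lipschitz functions $u_1,\dots,u_N$ are \emph{disjoint}, meaning that at most one is nonzero at each point, then their sum is $2K$-Lipschitz.

\section{Results and Proofs}\label{sec:results}

We begin with the gliding hump principle.

\begin{theorem}\label{thm:hump}
Let $h\in X$ be obtained from a family $(u_\omega)$ by an iterated limit in which one limit is taken in $\tau$ and the others in $\sigma$. Suppose that for every $N$,
\[
\lim_{\omega_1}\cdots\lim_{\omega_N}\|u_{\omega_1}+\dots+u_{\omega_N}\|\le K .
\]
Then $\|h\|\le8K\eps$.
\end{theorem}

\begin{proof}
By \eqref{eq:lsc} and $\sigma$-lower semicontinuity, $\|g+h\|\le(1+\eps)\lim_\omega\|g+u_\omega\|$ for every $g\in X$. Using this $N$ times to replace the copies of $h$ in $Nh$ one by one, we get $N\|h\|\le(1+\eps)^NK$. Take $N=\lceil1/\eps\rceil$, for which $(1+\eps)^N<8$.
\end{proof}

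\begin{lemma}\label{lem:escape}
If $f$ is $r$-escaping, $\|f\|\le1$, and $\|f_i\|_\infty\le2r$ for most $i$, then $\|[f]\|\le C\eps$.
\end{lemma}

\begin{proof}
Let $F$ run through the finite subsets of $M$, along an ultrafilter refining the order filter. Put
\[
u_{i,F}=f_i\cdot(1-d(\cdot,F)/r)_+ .
\]
These functions are $3$-Lipschitz, and $[f]=\tlim_i\slim_F u_{i,F}$. Given $F_1,\dots,F_{k-1}$, most $f_i$ vanish on the $r$-neighbourhood of their union. Thus $u_{i_1,F_1},\dots,u_{i_N,F_N}$ are disjoint when the indices are chosen successively, and Theorem \ref{thm:hump} applies with $K=6$.
\end{proof}

Next we estimate $[f]$ along curve fragments.

\begin{lemma}\label{lem:curve}
Let $A\subset\R$ be compact, let $\gamma:A\to M$ be $1$-Lipschitz, and let $f$ be null with $\|f\|\le1$. Then $|([f]\circ\gamma)'|\le C\eps$ almost everywhere on $A$.
\end{lemma}

\begin{proof}
By Kirchheim's theorem \cite[Theorem 2 and Lemma 4]{Kirc}, the metric derivative of $\gamma$ exists almost everywhere. Moreover, the set where it is positive is covered, up to a null set, by countably many compact sets on each of which $\lambda|t-t'|\le d(\gamma(t),\gamma(t'))\le2\lambda|t-t'|$ for some $0<\lambda\le1$. Where the metric derivative vanishes there is nothing to prove. After rescaling the parameter we may therefore assume instead that
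\[
|t-t'|\le d(\gamma(t),\gamma(t'))\le2|t-t'|,\qquad t,t'\in A.
\]

Put $S=\gamma(A)$, let $J$ be the convex hull of $A$, and extend $\gamma^{-1}$ to a $1$-Lipschitz map $\pi:M\to J$. Extend $f_i\circ\gamma$ affinely across the gaps of $A$ to a $2$-Lipschitz function $\phi_i$ on $J$. Then
\[
f_i=\phi_i\circ\pi+q_i,\qquad \|q_i\|\le3,\qquad q_i|_S=0,
\]
and $\phi_i'\to0$ weak$^*$ in $L^\infty(J)$. We treat the two summands in turn.

Define a contraction $V:L^\infty(J)\to X$ by composing a primitive of $u\in L^\infty(J)$ with $\pi$. Let $y\in B_Y$. By the Yosida--Hewitt theorem \cite{YH}, $y\circ V=\nu_a+\nu_s$, where $\nu_a\in L^1(J)$ and $\nu_s$ is concentrated on each member of a decreasing sequence of sets $E_n$ with $|E_n|\to0$. For real $u$ with $|u|\le1$ we have $\nu_s(u)=y(h)$, where
\[
h=\tlim_nV(u1_{E_n})=\tlim_n\slim_{n'}V(u1_{E_n\setminus E_{n'}}).
\]
For $n_1<n_1'<n_2<n_2'<\cdots$ the sets $E_{n_k}\setminus E_{n_k'}$ are disjoint. Theorem \ref{thm:hump} with $K=1$ gives $|\nu_s(u)|\le8\eps$. Since $\nu_a(\phi_i')\to0$, we get $|y([\phi\circ\pi])|\le16\eps$. Hence $\|[\phi\circ\pi]\|\le32\eps$.

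Write $\chi_r=\chi_{S,r}$. Since $|q_i|\le3d(\cdot,S)$, we have $\|\chi_rq_i\|\le9$, and $\chi_rq_i\to0$ pointwise as $r\to0$. Put
\[
k=\slim_{r\to0}\,[\chi_rq]=\slim_{r\to0}\tlim_i\slim_{r'\to0}(\chi_r-\chi_{r'})q_i .
\]
For $r'<r$ the function $(\chi_r-\chi_{r'})q_i$ vanishes outside $S_{2r}\setminus S_{r'}$. Successive choices of indices therefore give disjoint functions, and $\|k\|\le C\eps$ by Theorem \ref{thm:hump}.

Finally, $(1-\chi_r)q_i$ vanishes on $S_r$. By Lemma \ref{lem:local}, the derivative of $[(1-\chi_r)q]\circ\gamma$ is at most $C\eps$ in modulus almost everywhere on $A$. This bound passes to the $\sigma$-limit $[q]-k$ as $r\to0$, because the derivatives converge weak$^*$ in $L^\infty(A)$.
\end{proof}

\begin{proposition}\label{prop:uniform}
If $f$ is uniformly null and $\|f\|\le1$, then $\|[f]\|\le C\eps$.
\end{proposition}

\begin{proof}
Put $h=[f]$. Suppose first that there is a compact set $K\subset M$ such that, for each $r>0$, most $f_i$ vanish off $K_r$. Fix $a,b\in M$, and enlarge $K$ to contain them.

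Call a pair $(z,z')$ \emph{$r$-short} if $z,z'\in K_r$ and $d(z,z')\le r$. Give such a pair the cost $d(z,z')/2$, and every other pair the cost $d(z,z')$. Let $d_r(u,v)$ be the infimum of the total costs of finite chains from $u$ to $v$. As $r\downarrow0$, the metrics $d_r$ increase to a metric $d_0\le d$.

If a pair is not $r$-short, then either both points lie outside $K_{r/2}$ or their distance is at least $r/2$. Since $\|f_i\|_\infty\to0$, Lemma \ref{lem:test} applies with $g=d_r(u,\cdot)$ and $c=1/2$. Letting $r\to0$, we obtain
\begin{equation}\label{eq:gap}
|h(u)-h(v)|\le2\eps\,d(u,v)\quad\text{whenever }d_0(u,v)=d(u,v).
\end{equation}

For $r=1/n$, choose a chain from $a$ to $b$ of cost at most $d_{1/n}(a,b)+1/n$. Deleting a vertex outside $K_{1/n}$ does not increase the cost, so we may take all vertices in $K_{1/n}$. Parametrizing by accumulated length gives a $1$-Lipschitz map $\gamma_n$ on a finite set $A_n\subset[0,2d(a,b)+2/n]$. By compactness of $K$, a subsequence of the graphs converges in the Hausdorff metric. The limit is the graph of a $1$-Lipschitz map $\gamma:A\to K$, where $A\subset[0,2d(a,b)]$ is compact, $\gamma(\min A)=a$ and $\gamma(\max A)=b$.

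A gap $(t,t')$ of $A$ is a limit of gaps of $A_n$. The corresponding steps $(u_n,v_n)$ converge to $(\gamma(t),\gamma(t'))$ and are eventually not $1/n$-short. The choice of the chains gives
\[
d_0(u_n,v_n)\ge d_{1/n}(u_n,v_n)\ge d(u_n,v_n)-1/n .
\]
Thus \eqref{eq:gap} applies to $(\gamma(t),\gamma(t'))$. Together with Lemma \ref{lem:curve}, this shows that the affine extension of $h\circ\gamma$ has derivative at most $C\eps$ in modulus almost everywhere. Hence $|h(b)-h(a)|\le C\eps\,d(a,b)$, which settles the first case.

In general, fix $y\in B_Y$. For a bounded real Lipschitz function $\phi$ we have $\|\phi f\|\le\|\phi\|_\infty$, because $f$ is uniformly null. Hence
\[
y([\phi f])=\int\phi\,d\nu
\]
for a Radon measure $\nu$ on the spectrum $\widehat M$ of the uniform closure of the bounded Lipschitz functions. The functions $d_z=\min(d(z,\cdot),1)$ extend continuously to $\widehat M$. For $0<r\le1/2$ put
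\[
Z_r=\{\xi\in\widehat M: d_z(\xi)\ge2r\text{ for all }z\in M\}.
\]
If $d_{z_n}(\xi)\to0$, then $(z_n)$ is a Cauchy sequence and $\xi$ is its limit in $M$. So $\widehat M\setminus M$ is the increasing union of the closed sets $Z_r$ as $r\downarrow0$.

For finite $F\subset M$, the functions $\phi_F=1-\chi_{F,r}$ equal $1$ on $Z_r$. As $F$ grows they decrease to an upper semicontinuous function $\phi_\infty$ on $\widehat M$. Let $\psi$ be real and Lipschitz with $|\psi|\le1$. The family $(\psi\phi_Ff_i)$, with the limit taken first in $i$ and then in $F$, is $r$-escaping, uniformly null, and of norm at most $1$. Lemma \ref{lem:escape} gives
\[
\Bigl|\int\psi\phi_\infty\,d\nu\Bigr|=\lim_F|y([\psi\phi_Ff])|\le C\eps .
\]
Consequently $|\nu|(Z_r)\le C\eps$ for all $r$. By regularity there is a compact $K\subset M$ with $|\nu|(\widehat M\setminus K)\le C\eps$.

The first case applies to the family $(\chi_{K,r}f_i)$, with the limit taken first in $i$ and then as $r\to0$. Therefore
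\[
|y(h)|=|\nu(\widehat M)|\le\Bigl|\lim_{r\to0}\int\chi_{K,r}\,d\nu\Bigr|+C\eps\le C\eps .
\]
Taking the supremum over $y\in B_Y$ finishes the proof.
\end{proof}

It remains to treat escaping families of arbitrary height. Lemma \ref{lem:escape} handles one dyadic layer at a time, but the number of layers is unbounded. The next argument removes the dependence on that number.

Fix distinct $a,b\in M$ and rescale the metric so that $d(a,b)=1$. Put
\[
p(z)=\min(d(a,z),1),\qquad \Lambda(f)=[f](b)-[f](a).
\]
Fix an integer $N\ge2$. A \emph{route} is a chain $R=(a=z_0,\dots,z_n=b)$ of length at most $1+2N^{-2}$ along which $p$ is nondecreasing. Its \emph{level set} is $\{p(z_0),\dots,p(z_n)\}\subset[0,1]$. The \emph{excess} of a step $(u,v)$ is
\[
d(u,v)-(p(v)-p(u))\ge0,
\]
and the excesses along a route sum to at most $2N^{-2}$. For $T\subset[0,1]$ we write $\rho_T(t)=\dist(t,T)$.

\begin{lemma}\label{lem:cut}
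Let $f\ge0$ be a null family of $1$-Lipschitz functions, and let $T$ be the level set of a route. Then
\[
\bigl|\Lambda(f)-\Lambda\bigl(f\wedge N^{-1}\rho_T(p)\bigr)\bigr|\le C(\eps\log N+N^{-2}).
\]
\end{lemma}

\begin{proof}
Put $f'=f\wedge N^{-1}\rho_T(p)$. Consider a step $(u,v)$ of the route, with length $\ell>0$ and excess $e$. Write $\Delta h=h(v)-h(u)$ and $s=N^{-3}\ell$.

Let $m$ be the least integer with $2^ms\ge4\ell$, so that $m\le C\log N$. Lemma \ref{lem:local} applies to $(f-2^ms)_+$. Lemma \ref{lem:escape} applies to each layer $f\wedge2^{j+1}s-f\wedge2^js$, $0\le j<m$. Hence
\begin{equation}\label{eq:layers}
|\Delta[f]-\Delta[f\wedge s]|\le C\eps\ell\log N,
\end{equation}
and the same holds for $f'$.

The family $q=f\wedge s-f'\wedge s$ satisfies $0\le q_i\le s$ and $\|q_i\|\le2$. Since $T$ has no point strictly between $p(u)$ and $p(v)$, we have $q_i(z)=0$ whenever
\[
p(z)\in J=[p(u)+Ns,\ p(v)-Ns].
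\]
Let $J'$ be $J$ shortened by $s$ at each end. Let $g$ be $p$ followed by the nearest point projection onto $J'$, or $g=0$ if $J'$ is empty.

Suppose that $g(z)<g(z')$. Then $g(z)\ge p(z)$. If $q_i(z)\ne0$, then $p(z)$ lies to the left of $J$, so $g(z)-p(z)\ge s$. Thus in all cases $g(z)-p(z)\ge q_i(z)$, and likewise $p(z')-g(z')\ge q_i(z')$. It follows that
\[
|g(z)-g(z')|+|q_i(z)-q_i(z')|\le p(z')-p(z)\le d(z,z').
\]
If instead $g(z)=g(z')$, we use $\|q_i\|\le2$. So Lemma \ref{lem:test} applies with $c=1/2$, and gives
\[
\tfrac12|\Delta[q]|\le(1+\eps)\ell-|J'|\le\eps\ell+e+4N^{-2}\ell .
\]
Combine this with \eqref{eq:layers} and sum over the steps.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $f$ be a family of $1$-Lipschitz functions, and put $w(z,z')=\sup_i|f_i(z)-f_i(z')|$. Suppose that the sum of $w$ over the steps of every route is at most $\theta$. Then $|\Lambda(f)|\le N^2\eps+\theta$.
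\end{lemma}

\begin{proof}
Put $c=N^{-2}$. Note that $w$ is a pseudometric with $w\le d$. Let $g(z)$ be the infimum of $\sum(d-cw)$ over all finite chains from $a$ to $z$. Then $|g(z)-g(z')|\le d(z,z')-cw(z,z')$, and Lemma \ref{lem:test} gives
\[
c|\Lambda(f)|\le1+\eps-g(b).
\]
It suffices to show that $g(b)\ge1-c\theta$.

Take a chain from $a$ to $b$ of length $1+e$, so that its excesses sum to $e$. If $e\ge2c$, then $\sum(d-cw)\ge(1-c)(1+2c)\ge1$. If $e<2c$, retain only the vertices at which $p$ is at least as large as at all earlier vertices. They form a route.

Let $z_k,z_{k'}$ be consecutive retained vertices. The part of the chain from $z_k$ to $z_{k'-1}$ has length $\lambda$ at most its total excess, since $p(z_{k'-1})\le p(z_k)$. The sum of $w$ from $z_k$ to $z_{k'}$ is at most $w(z_k,z_{k'})+2\lambda$. Hence the sum of $w$ over the whole chain is at most $\theta+2e$, and
\[
\sum(d-cw)\ge1+e-c\theta-2ce\ge1-c\theta. \qedhere
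\]
\end{proof}

\begin{proposition}\label{prop:escaping}
Let $f\ge0$ be an $r$-escaping family for some $r>0$, with $\|f\|\le1$. Then $\|[f]\|\le C\eps^{1/3}$.
\end{proposition}

\begin{proof}
We may assume that each $f_i$ is $1$-Lipschitz. With the notation above, it suffices to estimate $\Lambda(f)$. Choose a finite collection $\TT$ of level sets of routes which is $r$-dense, in the Hausdorff metric, among all such level sets. For $\mathbf T=(T_1,\dots,T_N)\in\TT^N$ put $T=T_1\cup\dots\cup T_N$ and
\[
f^{\mathbf T}=f\wedge N^{-1}(\rho_T(p)-r)_+ .
\]
Since $\rho_T=\min_j\rho_{T_j}$, applying Lemma \ref{lem:cut} $N$ times takes us from $f$ to $f\wedge N^{-1}\rho_T(p)$. The difference between this family and $f^{\mathbf T}$ is $r$-escaping, bounded by $r$, and of norm at most $2$, so Lemma \ref{lem:escape} applies to half of it. Thus
\begin{equation}\label{eq:T}
|\Lambda(f)-\Lambda(f^{\mathbf T})|\le C(N\eps\log N+N^{-1}),\qquad\mathbf T\in\TT^N.
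\end{equation}

For $T_0\in\TT$ let
\[
A(T_0,\mathbf T)=\{x\in[0,1]:\rho_{T_0}(x)<\rho_{T_j}(x)\text{ for }j=1,\dots,N\}.
\]
Suppose that $T_0,\dots,T_N$ are independent samples from any one distribution on $\TT$. At each $x$, at most one of the numbers $\rho_{T_j}(x)$, $0\le j\le N$, is strictly smaller than all the others. By symmetry, the expected measure of $A(T_0,\mathbf T)$ is at most $1/(N+1)$. The minimax theorem for finite matrices now provides a random $\mathbf T\in\TT^N$ such that
\begin{equation}\label{eq:minimax}
\mathbb E\,|A(T_0,\mathbf T)|\le N^{-1}\quad\text{for every }T_0\in\TT.
\end{equation}
Put $\bar f=\mathbb Ef^{\mathbf T}$. This is a finite convex combination of families of $1$-Lipschitz functions.

Let $R$ be any route, let $T'$ be its level set, and choose $T_0\in\TT$ within distance $r$ of $T'$. Fix $\mathbf T$, and consider a step $(u,v)$ of $R$, with $I=[p(u),p(v)]$. There are two cases.

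If $\dist(I,T)\le r$, then $f_i^{\mathbf T}(u)$ and $f_i^{\mathbf T}(v)$ both lie in $[0,N^{-1}|I|]$.

If $\dist(I,T)>r$, then $\rho_T>\rho_{T'}+r\ge\rho_{T_0}$ on $I$, so $I\subset A(T_0,\mathbf T)$. Here we bound the increment of $f_i^{\mathbf T}$ by $d(u,v)$, which is $|I|$ plus the excess of the step.

Both bounds are independent of $i$, and the intervals $I$ tile $[0,1]$. Summing over the steps and using \eqref{eq:minimax}, we see that $\bar f$ satisfies the hypothesis of Lemma \ref{lem:flat} with $\theta=2N^{-1}+2N^{-2}$. Together with \eqref{eq:T}, this gives
\[
|\Lambda(f)|\le C(N^2\eps+N^{-1}).
\]
Take $N=\lceil2\eps^{-1/3}\rceil$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every pointed metric space $M$, every $0\le\eps\le1$ and every $\eps$-predual $Y$ of $\Lip_0(M)$,
\[
\sup_{y\in B_Y}\dist(y,\F(M))\le C\eps^{1/3},\qquad
\sup_{\mu\in B_{\F(M)}}\dist(\mu,Y)\le C\eps^{1/3}.
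\]
In particular, $\F(M)$ is the only isometric predual of $\Lip_0(M)$.
\end{theorem}

\begin{proof}
As noted earlier, we may assume $\eps>0$. Let $f\ge0$ be a null family with $\|f\|\le1$. For every $r>0$,
\[
[f]=[(f-2r)_+]+[f\wedge2r].
\]
Take $\tau$-limits as $r\to0$. By Proposition \ref{prop:escaping} and \eqref{eq:lsc}, the first term has a limit of norm at most $C\eps^{1/3}$. The limit of the second is the $\tau$-limit of the uniformly null family $(f_i\wedge2r)$, indexed by $r$ and $i$, so Proposition \ref{prop:uniform} applies to it. Splitting into real and imaginary, positive and negative parts, we conclude that
\begin{equation}\label{eq:null}
\Bigl\|\tlim_if_i\Bigr\|\le C\eps^{1/3}\sup_i\|f_i\|
\end{equation}
for all bounded, pointwise null collections of scalar functions.

By Goldstine's theorem, each $\Phi\in B_{X^{**}}$ is the weak$^*$ limit of elements $f_i\in B_X$. If $\Phi$ annihilates $\F(M)$, then $f_i\to0$ pointwise. For $y\in B_Y$, \eqref{eq:null} then gives
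\[
|\Phi(y)|=\Bigl|y\Bigl(\tlim_if_i\Bigr)\Bigr|\le C\eps^{1/3}.
\]
The first estimate follows by the Hahn--Banach theorem.

If instead $\Phi$ annihilates $Y$, then $f_i\to0$ in $\tau$. Let $h$ be the pointwise limit of $f_i$. Applying \eqref{eq:null} to $f_i-h$ gives $\|h\|\le2C\eps^{1/3}$. Since $\Phi(\mu)=\mu(h)$ for $\mu\in\F(M)$, the second estimate follows.
\end{proof}

\begin{corollary}\label{cor:iso}
There are absolute constants $c,C>0$ with the following property. Suppose that $\F(M)$ is complemented in its bidual by a projection of norm $K$. Let $T:\Lip_0(M)\to Z^*$ be an isomorphism with $\|T\|=1$ and $\|T^{-1}\|\le1+\eps$, where $\eps\le cK^{-3}$. Then there is an isomorphism $S:Z\to\F(M)$ such that
\[
\|T-S^*\|\le CK\eps^{1/3}.
\]
\end{corollary}

\begin{proof}
Let $Q$ be the projection, put $Y=T^*Z$, and let $\theta$ be the bound in Theorem \ref{thm:main}. Since $I-Q$ vanishes on $\F(M)$,
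\[
\|Qy-y\|\le(1+K)\theta\|y\|,\qquad y\in Y.
\]
For small $c$, the operator $Q|_Y$ is thus bounded below. Every point of $B_{\F(M)}$ lies within $K\theta<1$ of its range, so it maps onto $\F(M)$ by Riesz's lemma. Put $S=QT^*|_Z$. Then $\|T-S^*\|=\|T^*|_Z-S\|\le(1+K)\theta$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $T:\Lip_0(M)\to Z^*$ be a surjective linear isometry. Theorem \ref{thm:main} gives $T^*Z=\F(M)$, so $T$ is the adjoint of an isometry of $Z$ onto $\F(M)$. Thus $\Lip_0(M)$ and $\Lip_0(M')$ are isometric if and only if $\F(M)$ and $\F(M')$ are. Moreover, every surjective linear isometry between Lipschitz spaces preserves bounded pointwise convergence.
\end{example}

In the remaining examples the scalars are real.

\begin{example}
Let $E$ be a finite-dimensional normed space. C\'uth, Kalenda and Kaplick\'y \cite{CKK} proved that $\F(E)$ is complemented in its bidual. By Corollary \ref{cor:iso}, there is $\eps_E>0$ such that a Banach space $Z$ is isomorphic to $\F(E)$ as soon as the Banach--Mazur distance between $Z^*$ and $\Lip_0(E)$ is less than $1+\eps_E$.
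\end{example}

\begin{example}
A metric space is purely $1$-unrectifiable if it contains no bi-Lipschitz copy of a compact subset of $\R$ of positive measure. By \cite{AGPP}, a complete space has this property exactly when its free space has the Radon--Nikod\'ym property. If the space is also proper, its free space is a dual space, and hence $1$-complemented in its bidual.

Corollary \ref{cor:iso} therefore gives an absolute constant $\eps_0>0$ with the following property. Let $M$ be proper and purely $1$-unrectifiable, let $M'$ be complete, and suppose that the Banach--Mazur distance between $\Lip_0(M)$ and $\Lip_0(M')$ is less than $1+\eps_0$. Then $\F(M')\simeq\F(M)$, and $M'$ is purely $1$-unrectifiable.

The bound on the distance cannot be dropped. Candido, C\'uth and Doucha \cite{CCD} showed that $\Lip_0(\Z^n)$ is isomorphic to $\Lip_0(\R^n)$. By the above, every such isomorphism has distortion at least $1+\eps_0$.
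\end{example}

\end{document}
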